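\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cN}{\mathcal N}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Multi-kinks of non-integrable gKdV equations]{Global stability, collisions and soliton resolution for multi-kinks of non-integrable gKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q53; Secondary 35B35, 35B40, 37K40}
\keywords{defocusing gKdV equation, multi-kink, collision, stability, soliton resolution, Kac--van Moerbeke lattice}

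\begin{document}
\begin{abstract}
We consider defocusing generalized KdV equations with an arbitrary nondegenerate double-well potential. For every $N$, we prove that the set of sums of $N$ widely separated kinks and antikinks is $H^1$-stable for all $t\in\R$, through all collisions. The data need not be well-prepared, and the equation need not be integrable. Every solution in a fixed neighborhood of this set resolves, ahead of the radiation, into exactly $\lfloor N/2\rfloor$ solitons, and one kink if $N$ is odd. For small radiation, the incoming and outgoing speeds are given at main order by the spectrum of a Jacobi matrix.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper deals with the global dynamics of several kinks of the \emph{defocusing}, generalized Korteweg-de Vries (gKdV) equation $u_t+(u_{xx}-f(u))_x=0$. We assume that it has a nondegenerate kink, in the sense of Zhidkov \cite{Z} (hypotheses {\bf (c)}--{\bf (e)} in \cite{Mu2}). In the frame of this kink, and after an affine change of $u$, the equation reads
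\be\label{gKdV}
u_t=\partial_x\mu(u),\qquad \mu(u):=-u_{xx}+W'(u),\qquad (t,x)\in\R^2,
\ee
where
\be\label{W}
W(\pm1)=W'(\pm1)=0,\quad W''(\pm1)=\ka_\pm^2,\quad \ka_\pm>0,\quad W>0\ \hbox{ on }(-1,1).
\ee
The potential $W=\frac14(1-u^2)^2$ gives the integrable modified KdV (mKdV) equation. The non-integrable nonlinearities $f(u)=u^5,u^7,\dots$ are also covered, and $W$ need not be even. Equation (\ref{gKdV}) is invariant under translations and under $u(t,x)\mapsto u(-t,-x)$.

The \emph{kink} is the stationary solution $H$ given by $H'=\sqrt{2W(H)}$, $H(0)=0$. For some $A_\pm>0$ one has
$$
|H(\pm x)\mp1|\sim A_\pm e^{-\ka_\pm x},\qquad H'(\pm x)\sim\ka_\pm A_\pm e^{-\ka_\pm x},\qquad x\to+\infty.
$$
The \emph{antikink} is $H(-x)$.

In order to quote the Cauchy theory of Palacios \cite{Pa}, we take $W$ to be a real entire function, for instance a polynomial. Then (\ref{gKdV}) is locally well-posed for $H^1$ perturbations of $\pm1$ and of $H(\pm x)$, with continuous dependence and persistence of regularity. A solution extends as long as the $H^1$ norm of the perturbation stays bounded, and it conserves the energy
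$$
E[u]:=\int_\R\Big(\frac12u_x^2+W(u)\Big)dx.
$$
Analyticity plays no other role.

\medskip

The kink is orbitally stable (Zhidkov \cite{Z}). For mKdV it is also asymptotically stable (Merle-Vega \cite{MV}, see also Buckmaster-Koch \cite{BK}). Mu\~noz \cite{Mu2} proved that the multi-kinks of mKdV are stable for all $t\in\R$. His proof passes through the collisions by means of the explicit solutions. Long-time asymptotics for mKdV with localized perturbations of a nonzero background are also available by inverse scattering \cite{ZXF}.

For a general nonlinearity, \cite{Mu2} obtains stability for positive times and \emph{well-prepared} data, as in Martel-Merle-Tsai \cite{MMT}. This means that the waves have distinct speeds and are ordered so that they never meet. The collision problem for an odd number of kinks is left open there.

Collisions in non-integrable gKdV equations have been described for \emph{two} solitons, either very different or nearly equal; see Mizumachi \cite{Mi}, Martel-Merle \cite{MM2,MM3} and Mu\~noz \cite{Mu1}. For wave equations, Moutinho \cite{Mou} treats the slow collision of two $\phi^6$ kinks. Chen-Jendrej \cite{CJ} and Jendrej-Lawrie \cite{JL} study pure multi-kinks in one time direction. We know of no result which follows an open set of solutions of a non-integrable gKdV equation, for all times, through the collisions of an arbitrary number of waves. We prove such a result here.

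\begin{defn}[$N$-kink configurations]\label{DefK}~

Let $N\ge1$, $\phi_0\in\{-1,1\}$ and $\phi_j:=(-1)^j\phi_0$. We write $\ka_j,A_j$ for the values $\ka_\pm,A_\pm$ at the vacuum $\phi_j$. Given $X=(x_1,\dots,x_N)$ with $x_1<\dots<x_N$, we set
$$
H_k:=H(\phi_k(\cdot-x_k)),\qquad K(X):=\phi_0+\sum_{k=1}^N(H_k-\phi_{k-1}).
$$
The \emph{gaps} and the \emph{interactions} of $K(X)$ are
$$
d_j:=x_{j+1}-x_j,\qquad a_j:=e^{-\ka_jd_j}\quad(1\le j\le N-1),\qquad \bar a(X):=\max_ja_j,
$$
with $\bar a=0$ if $N=1$.
\end{defn}

Adjacent kinks attract each other at the level of the energy: $K(X)$ has less energy than $N$ isolated kinks. Energy conservation alone therefore allows two of them to merge while emitting radiation. Our first result excludes this, for all times.

\begin{thm}[Global stability of $N$-kinks]\label{T1}~

Let $W$ satisfy (\ref{W}) and let $N\ge1$. There exist $\delta_0,C>0$ such that the following holds. Assume that, for some $X^0$,
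\be\label{data}
\al:=\|u_0-K(X^0)\|_{H^1(\R)}\le\delta_0,\qquad a:=\bar a(X^0)\le\delta_0 .
\ee
Then the solution $u$ of (\ref{gKdV}) with $u(0)=u_0$ is global. There is $X\in C^1(\R,\R^N)$, with $|X(0)-X^0|\le C(\al+\sqrt a)$, such that for all $t\in\R$,
$$
\|u(t)-K(X(t))\|_{H^1(\R)}+|X'(t)|\le C(\al+\sqrt a),\qquad \bar a(X(t))\le C(a+\al^4).
$$
\end{thm}

A kink and an antikink at a large distance $d$, enclosing the vacuum $\phi=\pm1$, are close to an exact \emph{flat soliton} $Q_d^\phi(x+st)$ with $s\sim\ka_\phi^2A_\phi^2e^{-\ka_\phi d}$ (Lemma \ref{Sol} below). The next result says that the kinks always end up paired in this way.

\begin{thm}[Soliton resolution]\label{T2}~

There is $\beta=\beta(W)>0$ such that, for $\delta_0$ small enough, every solution in Theorem \ref{T1} has the following properties as $t\to+\infty$. Let $M:=\lfloor N/2\rfloor$.
\begin{enumerate}
\item For $1\le l\le M$, the gap $d_{2l-1}(t)$ has a finite limit $d_l^+$. The gaps of even index tend to $+\infty$.
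\item Both $x_{2l-1}'(t)$ and $x_{2l}'(t)$ tend to $-s_l^+$, where $s_l^+$ is the speed of $Q^{\phi_1}_{d_l^+}$, and $s_1^+\ge\dots\ge s_M^+>0$. If $N$ is odd, $x_N'(t)\to0$.
\item Let $B(t):=\phi_0$ for $N$ even, and $B(t):=H(\phi_N(\cdot-x_N(t)))$ for $N$ odd. Then
$$
\Big\|u(t)-B(t)-\sum_{l=1}^M\Big[Q^{\phi_1}_{d_l^+}\Big(\cdot-\frac{x_{2l-1}(t)+x_{2l}(t)}2\Big)-\phi_0\Big]\Big\|_{H^1(x>-\beta t)}\to0 .
$$
\end{enumerate}
The same statement holds for $u(-t,-x)$. Thus, as $t\to-\infty$, the kinks are paired starting from the right, and they form solitons of speeds $s_1^-\ge\dots\ge s_M^->0$.
\end{thm}

Finally, we compute the outcome of the collisions. Let $J$ be the symmetric, tridiagonal $N\times N$ matrix with zero diagonal and
$$
J_{j,j+1}:=\sqrt{\ka_j}\,A_j\,e^{-\ka_j(x^0_{j+1}-x^0_j)/2}.
$$
Denote its positive eigenvalues by $\sigma_1>\dots>\sigma_M$.

\begin{thm}[The collision law]\label{T3}~

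Let $N\ge2$, and assume in addition that $\al^2\le a$. Then, uniformly in the data as $a\to0$,
$$
s_l^+=\ka_1\sigma_l^2+o(a),\qquad s_l^-=\ka_{N-1}\sigma_l^2+o(a),\qquad l=1,\dots,M.
$$
\end{thm}

\noindent{\bf Remarks.}

\noindent
1. The neighborhood (\ref{data}) is {\bf uniform}. The gaps may be of unrelated sizes, and $\al$ may be much larger than every interaction. It contains solitons which are about to collide, and solitons with arbitrarily close speeds.

\smallskip\noindent
2. For $N=1$, Theorem \ref{T2} gives the asymptotic stability of every kink satisfying (\ref{W}). For $N=2$ it gives the asymptotic stability of flat solitons, in a neighborhood which does not depend on their width. In the general result of Martel-Merle \cite{MM1}, the neighborhood depends on the soliton.

\smallskip\noindent
3. For $N$ odd, the theorems solve the collision problem raised in \cite{Mu2} in the regime of flat solitons. All $M$ solitons cross the kink and survive with reversed polarity. At main order, each speed is multiplied by $\ka_1/\ka_0$. For $N$ even, the speeds are preserved at main order.

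\smallskip\noindent
4. The matrix $J$ is the Lax matrix of the Kac-van Moerbeke lattice \cite{KvM,Mo}. A reduction of kink dynamics to a first order lattice was derived formally, for the Gardner equation, by Gorshkov, Ostrovsky, Soustova and Irisov \cite{GOSI}. For mKdV our formula for the speed is $s\sim8e^{-\sqrt2d}$, in agreement with the explicit 2-kink in \cite{Mu2}.

\medskip
\noindent{\bf Final remarks.} The theorems do not cover collisions involving narrow solitons, and they do not describe the radiation in $x<-\beta t$. We also leave open whether these collisions can be exactly elastic for a non-integrable $W$.

\subsection*{Idea of the proofs}
The kinks should obey
\be\label{lattice}
x_k'\approx-s_{k-1}-s_k,\qquad s_j'\approx\ka_js_j(s_{j+1}-s_{j-1}),
\ee
where $s_j$ is the speed of the flat soliton of width $d_j$. The difficulty is that some gaps stay bounded forever, and two solitons may travel together for an arbitrarily long time. An error of the size of any power of a single $a_j$ is then not integrable in time. We use three ingredients.

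First, we replace $K(X)$ by a profile which contains the \emph{exact} soliton on every gap. Its error involves only the products $a_ja_{j+1}$.

Second, we prove a virial estimate valid for every $W$. With the kink itself as a weight, the derivative of the linearized energy is a perfect square, see (\ref{square}). This is in the line of the virial arguments of \cite{Ma,MM1,BK}, and it bounds the local radiation in $L^2_t$.

Third, we measure each gap by a local mass with a correction linear in the radiation, as is done for momenta in \cite{MM3,JL}. The mass is cut where the tails of the two neighboring solitons balance, and there its flux has a sign. This yields a version of (\ref{lattice}) which is accurate enough to keep the Lyapunov function $\sum_jjs_j/\ka_j$ of the lattice. Its dissipation controls the products $a_ja_{j+1}$, and the argument closes.

\section{Proof of Theorem \ref{T1}}\label{S2}

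Constants depend only on $W$ and $N$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product. Let $\ka_*:=\min\ka_\pm$. The number $\ga\in(0,\ka_*/100)$ depends only on $W$, and is fixed in the proof of Lemma \ref{Vir}. We start with the solitons.

\begin{lem}[Flat solitons]\label{Sol}~

Let $\phi=\pm1$, $\ka:=\ka_\phi$, $\tilde\ka:=\ka_{-\phi}$, and
$$
K_d(x):=H(\phi(x+\tfrac d2))+H(-\phi(x-\tfrac d2))-\phi .
$$
For $d$ large there is a $C^1$ map $d\mapsto(\rho,s)\in H^2(\R)\times\R$, with $\rho$ even, such that $Q=Q_d^\phi:=K_d+\rho$ solves $\mu(Q)=s(Q+\phi)$. Set $y:=x-\frac d2$ and $\theta:=(\tilde\ka^2-s)^{1/2}$. As $d\to\infty$:
\begin{enumerate}
\item $s=(1+o(1))\ka^2A_\phi^2e^{-\ka d}$ and $|s'(d)|\lesssim e^{-\ka d}$.
\item $|\rho|+|\partial_x\rho|+|\partial_d\rho|\lesssim e^{-\frac9{10}\ka d}e^{-\ga|y|}$ for $x\ge0$.
\item $T:=Q-H(-\phi y)$ satisfies $|T|+|T_x|\lesssim e^{-\frac9{10}(\ka d+\tilde\ka y)}$ for $y\ge0$.
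\item $|Q+\phi|+|Q'|\lesssim e^{-\theta y}$ for $y\ge0$. If also $y\to\infty$, then
$$Q+\phi=(1+o(1))\phi A_{-\phi}e^{-\theta y},\qquad Q'=-(1+o(1))\theta(Q+\phi).$$
\item For some constant $C_\phi$, the function $\ell(d):=\frac14\|Q+\phi\|_{L^2}^2-C_\phi$ satisfies $\ell=d+o(1)$ and $\ell'=1+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
See Appendix \ref{AppB}.
\end{proof}

From now on $\bar a(X)\le\delta$, with $\delta$ small, and $o(1)$ denotes a quantity which tends to $0$ uniformly as $\delta\to0$. We write $\partial_k:=\partial/\partial x_k$.

For $1\le j\le N-1$, let $Q_j$ be the soliton $Q^{\phi_j}_{d_j}$ centered at $\frac12(x_j+x_{j+1})$, and let $s_j$ be its speed. Thus
$$
Q_j=H_j+H_{j+1}-\phi_j+\rho_j,\qquad q_j:=Q_j+\phi_j\in H^2(\R).
$$
We put $Q_0:=H_1$ and $Q_N:=H_N$. The quantities $a_j,s_j,\rho_j$ vanish for $j\notin\{1,\dots,N-1\}$. Define
\be\label{defR}
\begin{gathered}
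R:=K(X)+\sum_j\rho_j,\qquad v_k:=-s_{k-1}-s_k,\qquad S:=\partial_x\mu(R)-\sum_kv_k\partial_kR,\\
\om:=\sum_k\sech(\ga(x-x_k)),\qquad b:=\sum_j(a_ja_{j+1})^{3/4}.
\end{gathered}
\ee
On $I_i:=[x_i,x_{i+1}]$ one has $\om\gtrsim a_i^{1/100}$. Finally, let $T_j^+:=Q_j-H_{j+1}$ and $T_j^-:=Q_j-H_j$, so that $T_0^+=T_N^-=0$.

\begin{lem}[Approximate solution]\label{App}~

On $I_i$, $1\le i\le N-1$, one has
\be\label{Rgap}
R=Q_i+T_{i-1}^++T_{i+1}^-+O(b\om)=Q_{i-1}+Q_{i+1}-\phi_i+\rho_i+O(b\om).
\ee
Also $R=Q_1+O(b\om)$ for $x\le x_1$, and $R=Q_{N-1}+O(b\om)$ for $x\ge x_N$. These expansions can be differentiated once in $x$. Moreover, on $\R$,
\be\label{res}
\mu(R)=\sum_{j=1}^{N-1}s_jq_j+O(b\om),\qquad |S|\lesssim b\om,\qquad \partial_kR=-H_k'+o(1)\om .
\ee
\end{lem}

\begin{proof}
Assume $N\ge2$, since otherwise $R=H_1$. For each $i$ one has $R=Q_i+\sum_{j<i}T_j^++\sum_{j>i}T_j^-$. By Lemma \ref{Sol} (3),
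\be\label{Tb}
|T_j^+|\lesssim a_j^{9/10}e^{-\frac9{10}\ka_{j+1}(x-x_{j+1})},\qquad x\ge x_{j+1}.
\ee
The same holds for $\partial_xT_j^+$, and symmetrically for $T_j^-$. Hence $T_j^+=O(b\om)$ for $x\ge x_{j+2}$, and $T_j^-=O(b\om)$ for $x\le x_{j-1}$. This gives the expansions of $R$.

By the equations of $Q_j$ and $H_k$, the function $r:=\mu(R)-\sum_js_jq_j$ equals
$$
W'(R)-W'(Q_i)-\sum_{j<i}\big[W'(Q_j)-W'(H_{j+1})\big]-\sum_{j>i}\big[W'(Q_j)-W'(H_j)\big].
$$
For $x\le x_1$ take $i=1$, and for $x\ge x_N$ take $i=N-1$. In both cases $r=O(b\om)$. On $I_i$, Taylor's formula gives
$$
|r|\lesssim|T_{i-1}^+|\big(|T_i^-|+|T_{i+1}^-|\big)+|T_{i+1}^-||T_i^+|+b\om .
$$
There, Lemma \ref{Sol} (2) gives $|T_i^-|\lesssim e^{-\frac9{10}\ka_i(x_{i+1}-x)}$ and $|T_i^+|\lesssim e^{-\frac9{10}\ka_i(x-x_i)}$. With (\ref{Tb}) we get
$$
|r|\lesssim(a_{i-1}a_i)^{9/10}+(a_ia_{i+1})^{9/10}+b\om\lesssim b\om .
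$$
All the factors obey the same bounds after one differentiation, so $|r_x|\lesssim b\om$ as well.

Next, $\partial_kR=-H_k'+\partial_k\rho_{k-1}+\partial_k\rho_k$ and $|\partial_k\rho_j|\lesssim a_j^{9/10}\om$. Since $(\partial_j+\partial_{j+1})Q_j=-Q_j'$, we obtain
$$
S=r_x+\sum_js_j(\partial_j+\partial_{j+1})(R-Q_j)=r_x+\sum_js_j(\partial_j\rho_{j-1}+\partial_{j+1}\rho_{j+1})=O(b\om).\qedhere
$$
\end{proof}

We now take $u$ as in Theorem \ref{T1}, with $\delta_0\ll\delta$. By symmetry it is enough to consider $t\ge0$. We look for a decomposition
\be\label{dec}
u(t)=R(X(t))+\ve(t),\qquad\langle\ve,H_k'\rangle=0,\quad k=1,\dots,N.
\ee
The Jacobian of these conditions with respect to $X$ is $\|H'\|_{L^2}^2\,\mathrm{Id}+o(1)$. The Implicit Function Theorem thus gives a $C^1$ function $X(t)$ with
\be\label{init}
|X(0)-X^0|+\|\ve(0)\|_{H^1}\lesssim\al+a^{9/10}.
\ee
It is defined as long as
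\be\label{boot}
\|\ve(t)\|_{H^1}\le\delta,\qquad\bar a(X(t))\le\delta .
\ee
Let $[0,T]$ be any interval on which (\ref{boot}) holds. We put
$$
h_k:=|H_k'|,\qquad h:=\sum_kh_k,\qquad n:=\Big(\int\om\ve^2\Big)^{1/2},\qquad m_k:=x_k'-v_k .
$$
The equation of $\ve$ is
\be\label{eqe}
\ve_t=\nu_x+F,\qquad\nu:=-\ve_{xx}+W'(R+\ve)-W'(R),\qquad F:=S-\sum_km_k\partial_kR .
\ee

\begin{lem}[Modulation and expansion of the energy]\label{Mod}~

On $[0,T]$ one has
\be\label{mod}
\sum_k|m_k|\lesssim\int h|\ve|+b\lesssim n+b,\qquad|F|\lesssim(n+b)\om,
\ee
\be\label{ener}
\|\ve(t)\|_{H^1}^2\lesssim\al^2+a+\bar a(X(t)).
\ee
In particular $X'=o(1)$, and
\be\label{dd}
d_j'=s_{j-1}-s_{j+1}+O(n+b).
\ee
\end{lem}

\begin{proof}
Differentiating (\ref{dec}) gives
$$
\sum_lm_l\langle\partial_lR,H_k'\rangle+(m_k+v_k)\langle\ve,H_k''\rangle=-\langle\nu,H_k''\rangle+\langle S,H_k'\rangle .
$$
After two integrations by parts, the right-hand side is $O(\int h_k|\ve|+b)$. The matrix of the system is $-\|H'\|^2_{L^2}\mathrm{Id}+o(1)$, and (\ref{mod}) follows.

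By (\ref{res}), $\|\mu(R)\|_{L^\infty}\lesssim\bar a$ and $\|\mu(R)\|_{L^2}\lesssim\sqrt{\bar a}$. The first bound gives $|\partial_kE[R]|\lesssim\bar a$. We integrate this along the path $(x_k+k\tau)_k$, $0\le\tau<\infty$, and find $E[R]=NE[H]+O(\bar a)$. Therefore
$$
E[u]=NE[H]+\frac12\int(\ve_x^2+W''(R)\ve^2)+O\big(\bar a+\sqrt{\bar a}\|\ve\|_{L^2}+\|\ve\|_{H^1}^3\big).
$$
We prove in Appendix \ref{AppA} that
\be\label{coer}
\int(\ve_x^2+W''(R)\ve^2)\ge c\|\ve\|_{H^1}^2-C\sum_k\langle\ve,H_k'\rangle^2 .
\ee
Conservation of the energy and (\ref{init}) then give (\ref{ener}).
\end{proof}

Next we control the radiation. Let
$$
G:=\tfrac12\ve_x^2+W(R+\ve)-W(R)-W'(R)\ve,\qquad\Theta_0(x):=\int_{-\infty}^x\sech(\ga y)\,dy,
$$
and, for $\xi\in\R$,
$$
\mathcal I_\xi(t):=\int\Theta_0(x-\xi+\ga t)\,G(t,x)\,dx .
$$

\begin{lem}[Virial estimate]\label{Vir}~

There is a functional $\mathcal V$, with $|\mathcal V(t)|\lesssim\|\ve(t)\|_{H^1}^2$, such that for all $\xi\in\R$, $\tau\in\{0,1\}$ and $0\le t_1\le t_2\le T$,
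\be\label{vir}
\big[\mathcal V+\tau\mathcal I_\xi\big]_{t_1}^{t_2}+c\int_{t_1}^{t_2}n^2\le C\int_{t_1}^{t_2}b^2 .
\ee
\end{lem}

\begin{proof}
Every term in (\ref{vir}) will be continuous with respect to $u\in C_tH^1$, so we may assume that $u$ is smooth. Set
$$
[\ve]^2:=\ve^2+\ve_x^2+\ve_{xx}^2,\qquad\cN^2:=\int\om[\ve]^2,\qquad\cN_0^2:=\int h[\ve]^2 .
$$
For bounded weights $\psi,\vartheta$, let $\mathcal J[\psi,\vartheta]:=\int(\psi G+\frac12\vartheta\ve^2)$. From (\ref{eqe}),
\be\label{dJ}
\begin{split}
\frac{d\mathcal J}{dt}={}&-\frac12\int\psi_x\nu^2+\int(\psi_x\ve_x-\vartheta\ve)_x\,\nu+\int(\psi\nu-\psi_x\ve_x+\vartheta\ve)F\\
&+\int\Big(\psi_tG+\frac12\vartheta_t\ve^2\Big)+\int\psi\big(W'(R+\ve)-W'(R)-W''(R)\ve\big)R_t .
\end{split}
\ee
The last integral is $o(1)\cN^2$, because $R_t=o(1)\om$. Note also that
\be\label{Fexp}
F=\sum_lm_lH_l'+O(b\om)+o(1)\cN_0\,\om,\qquad|m_l|\lesssim\cN_0+b .
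\ee

\smallskip\noindent
1. \emph{The kink as a weight.} Fix $k$ and take $\psi=\psi_k:=\int_{-\infty}^xh_k$, $\vartheta=h_k'$. Let $L_k:=-\partial_x^2+W''(H_k)$. Since $L_kh_k=0$, one has
$$
(h_k\ve_x-h_k'\ve)_x=h_k\ve_{xx}-h_k''\ve=-h_kL_k\ve .
$$
Moreover $\nu=L_k\ve+O((|R-H_k|+|\ve|)|\ve|)$ and $h_k|R-H_k|=o(1)\om$. Hence the first two terms of (\ref{dJ}) add up to
\be\label{square}
-\frac32\int h_k(L_k\ve)^2+o(1)\cN^2 .
\ee
The fourth term is $o(1)\cN^2$.

For the third term we use (\ref{Fexp}). Since $L_k(\psi_kh_k)=-3h_kh_k'$, we have the cancellation
$$
\int(\psi_kL_k\ve-h_k\ve_x+h_k'\ve)h_k=\int\ve\,(-3h_kh_k'+2h_kh_k'+h_kh_k')=0 .
$$
For $l\ne k$, one has $h_kh_l=o(1)\om$, and $\psi_kH_l'$ is a constant multiple of $H_l'$ up to $o(1)\om$. Also $\langle\nu,H_l'\rangle=o(1)\cN$, because $L_lH_l'=0$. The third term is therefore $o(1)\cN^2+O(b\cN)$.

We prove in Appendix \ref{AppA} that
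\be\label{wcoer}
\langle\ve,h_k\rangle=0\quad\Longrightarrow\quad\int h_k(L_k\ve)^2\ge c\int h_k[\ve]^2 .
\ee
Summing over $k$, we get
\be\label{step1}
\frac d{dt}\sum_k\mathcal J[\psi_k,h_k']\le-c\cN_0^2+o(1)\cN^2+Cb\cN .
\ee

\smallskip\noindent
2. \emph{Slowly varying weights.} Take $\vartheta=0$ and $\psi=\Theta$, where $\Theta$ is either $\int_{-\infty}^x\om$ or $\Theta_0(x-\xi+\ga t)$. In both cases $0<\Theta_x\le N$ and $|\Theta_{xx}|,|\Theta_t|\le\ga\Theta_x$.

Let $U:=W''(R)$, so that $\nu=-\ve_{xx}+U\ve+O(\ve^2)$. After an integration by parts, the first, second and fourth terms of (\ref{dJ}) add up to
$$
-\int\Theta_x\Big(\frac32\ve_{xx}^2+2U\ve_x^2+\frac12U^2\ve^2+2U_x\ve\ve_x\Big)+(O(\ga)+o(1))\int\Theta_x[\ve]^2 .
$$
The constant in $O(\ga)$ depends only on $W$. One has
\be\label{Upos}
U\ge\ka_*^2-Ch-o(1),\qquad U^2\ge\ka_*^4-Ch-o(1),\qquad|U_x|\le Ch+o(1).
\ee
We fix $\ga$ so small that the $O(\ga)$ term is absorbed. By (\ref{Fexp}), the third term of (\ref{dJ}) is $O(\cN_0^2+b\cN)+o(1)\cN^2$. Thus
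\be\label{step2}
\frac d{dt}\mathcal J[\Theta,0]\le-c\int\Theta_x[\ve]^2+C\cN_0^2+o(1)\cN^2+Cb\cN .
\ee

\smallskip\noindent
3. \emph{Conclusion.} Let $\mathcal V:=\mathcal J[\int_{-\infty}^x\om,0]+B_0\sum_k\mathcal J[\psi_k,h_k']$, with $B_0$ large. For $\delta$ small, (\ref{step1}) and (\ref{step2}) give $(\mathcal V+\tau\mathcal I_\xi)'\le-c\cN^2+Cb^2$. Since $n\le\cN$, this proves (\ref{vir}).
\end{proof}

It remains to control the gaps. The solitons $Q_{i-1}$ and $Q_{i+1}$ decay in $I_i$ at the rates
$$
\theta_i^-:=(\ka_i^2-s_{i-1})^{1/2},\qquad\theta_i^+:=(\ka_i^2-s_{i+1})^{1/2}.
$$
If $d_i$ is very large, the true interaction across $I_i$ is therefore much bigger than $a_i$. We account for this by setting, for $1\le i\le N-1$,
\be\label{defp}
\la_i:=\frac{2\theta_i^-\theta_i^+}{\theta_i^-+\theta_i^+},\qquad z_i:=x_i+\frac{\la_id_i}{2\theta_i^-},\qquad p_i:=\ka_i^2A_i^2e^{-\la_i\ell_i},
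\ee
where $\ell_i:=\ell(d_i)$ is given by Lemma \ref{Sol} (5). The point $z_i$ balances the two tails:
$$
\theta_i^-(z_i-x_i)=\theta_i^+(x_{i+1}-z_i)=\tfrac12\la_id_i .
$$
We put $p_0=p_N=0$ and
$$
\tilde p_j:=p_{j-1}+p_{j+1},\qquad\Pi:=\sum_jp_jp_{j+1}.
$$
Since $0\le\ka_i-\la_i\lesssim\bar a$, one has
\be\label{pa}
a_i\lesssim p_i\lesssim\min(a_i^{99/100},\bar a),\qquad b^2=o(1)\Pi,\qquad\om(z_i)\lesssim e^{-\ga d_i/3}.
\ee

\begin{lem}[Corrected gaps]\label{Gap}~

For $1\le j\le N-1$ there is a $C^1$ function $Y_j=\ell_j+y_j$ on $[0,T]$ such that
\be\label{dY}
Y_j'=p_{j-1}-p_{j+1}+o(1)\tilde p_j+O(n^2+b^2),
\ee
\be\label{yb}
|y_j|\lesssim\sqrt{\tilde p_j}+b+|\langle q_j,\ve\rangle|,\qquad|\langle q_j,\ve\rangle|\lesssim\min\big(\sqrt{d_j}\,\|\ve\|_{L^2},\ p_j^{-1/10}n\big).
\ee
\end{lem}

\begin{proof}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,-1]$ and $\zeta=1$ on $[1,\infty)$. Put $\chi_j:=\zeta(\cdot-z_{j-1})-\zeta(\cdot-z_{j+1})$. The first term is replaced by $1$ if $j=1$, and the second by $0$ if $j=N-1$. Define
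$$
g_j:=\chi_j(R+\phi_j),\quad P_j:=\frac14\int\chi_j(R+\phi_j)^2,\quad Y_j:=P_j+\frac12\langle q_j,\ve\rangle-C_{\phi_j}.
$$

\smallskip\noindent
1. \emph{Comparison with the soliton.} We claim that
\be\label{cmp1}
|g_j-q_j|\lesssim\sum_{i=j\pm1}\sqrt{p_i}\,e^{-\frac12\ka_*|x-z_i|}+(\tilde p_j^{3/4}+b)\om,
\ee
\be\label{cmp2}
(|q_j|+|Q_j'|)\,|R-Q_j|\lesssim(\tilde p_j^{3/4}+b)\om .
\ee
Note that $g_j-q_j=\chi_j(R-Q_j)-(1-\chi_j)q_j$. On $I_j$, both bounds follow from (\ref{Rgap}) and (\ref{Tb}). By symmetry it is now enough to consider $x\ge x_{j+1}$. If $j=N-1$, then $\chi_j=1$ and $R-Q_j=O(b\om)$ there. Otherwise, by Lemma \ref{Sol} and (\ref{Rgap}),
\begin{align*}
|q_j|+|Q_j'|&\lesssim e^{-\theta_{j+1}^-(x-x_{j+1})}&&\hbox{for }x\ge x_{j+1},\\
|R-Q_j|&\lesssim e^{-\theta_{j+1}^+(x_{j+2}-x)}+(a_{j+1}^{9/10}+b)\om&&\hbox{on }I_{j+1}.
\end{align*}
At $x=z_{j+1}$ both exponentials are comparable to $\sqrt{p_{j+1}}$, which gives (\ref{cmp1}). Their product is $O(a_{j+1}^{9/10})$ on $I_{j+1}$, and the first one is $O(a_{j+1}^{9/10}\om)$ for $x\ge x_{j+2}$. This gives (\ref{cmp2}).

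Now
$$
4P_j-\|q_j\|_{L^2}^2=\int\big[(g_j-q_j)(R+\phi_j)+q_j(R-Q_j)\big],
$$
so the first bound in (\ref{yb}) holds. The second one follows from $\int q_j^2\lesssim d_j$ and $\int q_j^2/\om\lesssim d_je^{\ga d_j/2}$.

\smallskip\noindent
2. \emph{The flux at $z_i$.} Let $w:=R-\phi_i$ and $|x-z_i|\le1$. By (\ref{Rgap}) and Lemma \ref{Sol} (2), (4),
\begin{align*}
w&=-2\phi_i\ka_i^{-1}\sqrt{p_i}\cosh(\ka_i(x-z_i))+o(1)\sqrt{p_i}+O(b\om),\\
w_x&=-2\phi_i\sqrt{p_i}\sinh(\ka_i(x-z_i))+o(1)\sqrt{p_i}+O(b\om).
\end{align*}
At these points $s_iq_i=O(a_i)$ and $s_{i\pm1}q_{i\pm1}=o(1)\sqrt{p_i}$, while $s_lq_l=O(b\om)$ for $|l-i|\ge2$. Hence (\ref{res}) gives $\mu(R)=o(1)\sqrt{p_i}+O(b\om)$. Since $\om=o(1)$ here,
\be\label{flux}
\Phi:=2w\mu(R)+w_x^2-2W(R)=-4p_i+o(1)(p_i+b^2).
\ee

\smallskip\noindent
3. \emph{The derivative of $P_j$.} Let $w:=R+\phi_j$, which equals $R-\phi_i$ for $i=j\pm1$. Then $\Phi_x=2w\,\partial_x\mu(R)$ on $\R$. Since $R_t=\partial_x\mu(R)-F$,
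$$
P_j'=-\frac14\int\Phi\,\partial_x\chi_j-\frac12\langle g_j,F\rangle+\frac14\int w^2\partial_t\chi_j .
$$
By (\ref{dd}) and Lemma \ref{Sol} (1), one has $|z_i'|\lesssim o(1)+d_i(n+b)$. The last integral is thus bounded by a constant times
$$
\sum_{i=j\pm1}\big(o(1)+d_i(n+b)\big)\big(p_i+b^2\om(z_i)^2\big)\le o(1)\tilde p_j+C(n^2+b^2).
$$
With (\ref{flux}) we get
\be\label{dP}
P_j'=p_{j-1}-p_{j+1}-\tfrac12\langle g_j,F\rangle+o(1)\tilde p_j+O(n^2+b^2).
\ee

\smallskip\noindent
4. \emph{The linear correction.} From (\ref{eqe}),
$$
\langle q_j,\ve\rangle'=\langle\partial_tQ_j,\ve\rangle-\langle Q_j',\nu\rangle+\langle q_j,F\rangle .
$$
By (\ref{mod}), $\partial_tQ_j=s_jQ_j'+O((\tilde p_j+n+b)\om)$. On the other hand, $(-\partial_x^2+W''(Q_j))Q_j'=s_jQ_j'$. Together with (\ref{cmp2}), this gives
$$
\langle Q_j',\nu\rangle=s_j\langle Q_j',\ve\rangle+O\big((\tilde p_j^{3/4}+b+n)n\big).
$$
The two terms containing $s_j$ cancel, so that
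\be\label{dLam}
\langle q_j,\ve\rangle'=\langle q_j,F\rangle+o(1)\tilde p_j+O(n^2+b^2).
\ee
Finally, (\ref{cmp1}), (\ref{mod}) and $\om(z_i)=o(1)$ give
$$
|\langle g_j-q_j,F\rangle|\lesssim\big(o(1)\sqrt{\tilde p_j}+b\big)(n+b).
$$
We obtain (\ref{dY}) by adding (\ref{dP}) and one half of (\ref{dLam}).
\end{proof}

The correction $y_j$ need not be small when $d_j$ is large, so $e^{-\la_jY_j}$ is not comparable to $p_j$. We use its first order Taylor polynomial instead.

\begin{lem}[The perturbed lattice]\label{Lat}~

Let $\hat p_j:=p_j(1-\la_jy_j)$. Then
\be\label{dphat}
\hat p_j'=\ka_jp_j(p_{j+1}-p_{j-1})+o(1)\Pi+O(\bar a^{3/4}n^2),
\ee
\be\label{phat}
|\hat p_j-p_j|\lesssim o(1)\bar a+\bar a^{3/4}\|\ve\|_{L^2}.
\ee
\end{lem}

\begin{proof}
Estimate (\ref{phat}) follows from (\ref{yb}) and (\ref{pa}). A direct computation gives
$$
\hat p_j'=-\la_jp_jY_j'+\la_j^2p_j\ell_j'y_j-\la_j'p_j\big(\ell_j(1-\la_jy_j)+y_j\big).
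$$
We use repeatedly that $p_j\tilde p_j\le\Pi$ and $b^2=o(1)\Pi$. By (\ref{dY}), the first term has the form (\ref{dphat}).

By (\ref{dd}) and (\ref{yb}), the second term is bounded by a constant times
$$
p_j(\tilde p_j+n+b)\big(\sqrt{\tilde p_j}+b+p_j^{-1/10}n\big)\lesssim o(1)p_j\tilde p_j+p_j^{3/4}(n^2+b^2).
$$
Here we used
$$
p_j\sqrt{\tilde p_j}\,(n+b)\le p_j^{5/4}\tilde p_j+p_j^{3/4}(n+b)^2,\qquad p_j^{9/10}\tilde p_jn\le p_j\tilde p_j^2+p_j^{4/5}n^2 .
$$

For the third term, Lemma \ref{Sol} (1) and (\ref{dd}) give
$$
|\la_j'|\lesssim\sum_{i=j\pm1}a_i|d_i'|\lesssim\Pi+\tilde p_j(n+b).
$$
Since $|y_j|\lesssim\sqrt{d_j}$, this term is bounded by a constant times
$$
p_jd_j^2\big(\Pi+\tilde p_j(n+b)\big)\lesssim o(1)\Pi+p_j^{3/4}(n^2+b^2).\qedhere
$$
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{T1}.}
Let
$$
a_*:=\sup_{[0,T]}\bar a(X(t)),\qquad e_*:=\sup_{[0,T]}\|\ve(t)\|_{H^1},\qquad\mathcal L:=\sum_j\frac j{\ka_j}\,\hat p_j .
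$$
Since $\sum_jjp_j(p_{j+1}-p_{j-1})=-\Pi$, Lemma \ref{Lat} gives
$$
\mathcal L'\le-\tfrac12\Pi+Ca_*^{3/4}n^2 .
$$
Lemma \ref{Vir} and (\ref{pa}) give
\be\label{intn}
\int_0^tn^2\lesssim e_*^2+o(1)\int_0^t\Pi .
\ee
Therefore, for $t\in[0,T]$,
$$
\mathcal L(t)+\frac14\int_0^t\Pi\le\mathcal L(0)+Ca_*^{3/4}e_*^2 .
$$
We insert (\ref{phat}), (\ref{pa}) and (\ref{init}), and take the supremum in $t$:
$$
a_*+\int_0^T\Pi\lesssim a+o(1)a_*+a_*^{3/4}e_* .
$$
By Young's inequality, the left-hand side is $O(a+e_*^4)$. By (\ref{ener}), $e_*^4\lesssim\al^4+a^2+a_*^2$. Hence, for $\delta$ fixed and small,
\be\label{final}
a_*+\int_0^T\Pi\lesssim a+\al^4,\qquad e_*^2+\int_0^T(n^2+b^2)\lesssim\al^2+a .
\ee

For $\delta_0$ small, (\ref{final}) improves (\ref{boot}) by a factor $2$. Since $X'$ is bounded, $\|u(t)-K(X^0)\|_{H^1}$ stays bounded on bounded intervals. By continuity, $u$ is global and (\ref{final}) holds with $T=+\infty$. Finally $\|R-K\|_{H^1}\lesssim\bar a^{9/10}$, and $X'$ is estimated by (\ref{mod}). This proves Theorem \ref{T1}. \qed

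\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S3}

\noindent{\bf Proof of Theorem \ref{T2}.}
By (\ref{final}), $n^2$ and $b^2$ belong to $L^1(0,\infty)$.

\smallskip\noindent
1. \emph{Decay of $\ve$.} The function $t\mapsto\int h\ve^2$ is integrable. By (\ref{eqe}) and an integration by parts, it is also Lipschitz. Hence it tends to $0$.

By (\ref{vir}) with $\tau=0$, the bounded function $\mathcal V$ has a limit $\mathcal V_\infty$. Fix $t_1$ and apply (\ref{vir}) on $[t_1,t]$, with $\tau=1$ and $\xi=\ga t/2$. By dominated convergence, $\mathcal I_{\ga t/2}(t_1)\to0$ as $t\to\infty$. Therefore
$$
\limsup_{t\to+\infty}\int\Theta_0(x+\tfrac12\ga t)\,G(t,x)\,dx\le\mathcal V(t_1)-\mathcal V_\infty+C\int_{t_1}^\infty b^2 .
$$
The right-hand side tends to $0$ as $t_1\to\infty$. By (\ref{Upos}), $G\ge c(\ve_x^2+\ve^2)-Ch\ve^2$. We conclude that
\be\label{decay}
\|\ve(t)\|_{H^1(x>-\beta t)}\to0,\qquad\beta:=\ga/2 .
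\ee
For $\delta_0$ small one has $|X'|\le\beta/2$, so all the kinks eventually lie far inside this region.

\smallskip\noindent
2. \emph{The pairing.} By (\ref{yb}), $Y_j=d_j+O(\sqrt{d_j})$. Thus $Y_j$ is bounded below, and it is bounded if and only if $d_j$ is.

Let $j\le N-1$ be odd, and suppose that $p_{j-1}\in L^1(0,\infty)$. This is true for $j=1$, since $p_0=0$. Then (\ref{dY}) reads
$$
Y_j'=-(1+o(1))p_{j+1}+\hbox{(an integrable function)},
$$
where the $o(1)$ term is less than $\frac12$ in absolute value. Since $Y_j$ is bounded below, $p_{j+1}\in L^1(0,\infty)$ and $Y_j$ converges. By induction, $p_j$ is integrable for all even $j$, and $Y_j$ converges for all odd $j$.

For $j$ even, $a_j$ is integrable and Lipschitz, so $a_j\to0$. This implies $p_j\to0$ and $b\to0$. For $j$ odd, $d_j$ is bounded, and (\ref{decay}) gives $\langle q_j,\ve\rangle\to0$. Hence $y_j\to0$ by (\ref{yb}). Then $\ell(d_j)$ converges, and so does $d_j$. This proves (1).

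\smallskip\noindent
3. \emph{Conclusion.} By (\ref{mod}) and Step 1, $m_k\to0$. Since $x_k'=-s_{k-1}-s_k+m_k$, we get the limits in (2). The speeds are ordered because the gaps remain positive. Finally,
$$
R=B+\sum_{j\ \rm odd}(Q_j-\phi_0)+\sum_{j\ \rm even}\rho_j,\qquad 1\le j\le N-1,
$$
and the last sum tends to $0$ in $H^1$. Statement (3) now follows from (\ref{decay}) and the continuity of $d\mapsto Q_d^{\phi_1}$.

The function $u(-t,-x)$ satisfies (\ref{data}) with the kinks in reverse order, which gives the last assertion. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T3}.}
If $\al^2\le a$, then (\ref{final}) gives
\be\label{small}
a_*+e_*^2+\int_0^\infty(\Pi+n^2)\lesssim a .
\ee
In particular (\ref{boot}) holds with $\delta=C\sqrt a$, and all the $o(1)$ terms of Section \ref{S2} tend to $0$ with $a$.

Put $c_j:=p_j/\ka_j$ and $\hat c_j:=\hat p_j/\ka_j$. Since $\ka_j\ka_{j\pm1}=\ka_+\ka_-$, Lemma \ref{Lat} gives $c_j=O(a)$, $\hat c_j-c_j=o(a)$, and
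\be\label{KvM}
\hat c_j'=\ka_+\ka_-\,c_j(c_{j+1}-c_{j-1})+o(1)\Pi+O(a^{3/4}n^2).
\ee

Let $J(c)$ be the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{c_j}$. Expanding the determinant,
$$
\det(\sigma-J(c))=\sum_{k=0}^M(-1)^k\mathcal P_k(c)\,\sigma^{N-2k},
$$
where $\mathcal P_k(c)$ is the sum of the products $c_{j_1}\cdots c_{j_k}$ over all sets of $k$ pairwise non-adjacent indices. The lattice $c_j'=c_j(c_{j+1}-c_{j-1})$, with $c_0=c_N=0$, preserves the spectrum of $J(c)$ \cite{KvM,Mo}. In other words,
$$
\sum_j\frac{\partial\mathcal P_k}{\partial c_j}(c)\,c_j(c_{j+1}-c_{j-1})=0 .
$$
The polynomial $\mathcal P_k$ is homogeneous of degree $k$. Hence (\ref{KvM}) gives
$$
\Big|\frac d{dt}\mathcal P_k(\hat c)\Big|\le o(a^{k-1})\Pi+Ca^{k-1/4}n^2 .
$$
By (\ref{small}) and Theorem \ref{T2}, we obtain
\be\label{inv}
\mathcal P_k(c(+\infty))=\mathcal P_k(c(0))+o(a^k),\qquad1\le k\le M.
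\ee

At $t=0$ one has $c_j=J_{j,j+1}^2+o(a)$. Indeed, if $d_j\le a^{-1/2}$, then $(\ka_j-\la_j)d_j=o(1)$ and we use (\ref{init}). Otherwise both quantities are $o(a)$. At $t=+\infty$ one has $c_{2l}=0$ and, by Lemma \ref{Sol} (1), $c_{2l-1}=s_l^+/\ka_1+o(a)$.

Therefore (\ref{inv}) says that the elementary symmetric functions of the numbers $s_l^+/(\ka_1a)$ and of the numbers $\sigma_l^2/a$ differ by $o(1)$. Both families are bounded and ordered. By continuity of the roots of a monic polynomial, $s_l^+=\ka_1\sigma_l^2+o(a)$.

Reversing the order of the kinks preserves the spectrum of $J$ and replaces $\ka_1$ by $\ka_{N-1}$. This gives the formula for $s_l^-$. \qed

\appendix

\section{Proof of (\ref{coer}) and (\ref{wcoer})}\label{AppA}

\noindent
1. We prove (\ref{coer}) for any function $R$ such that $\|R-K(X)\|_{L^\infty}=o(1)$.

The essential spectrum of $L_k$ is $[\ka_*^2,\infty)$, and $L_kh_k=0$ with $h_k>0$. Thus $0$ is its simple, isolated, lowest eigenvalue, and
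$$
\langle L_kv,v\rangle\ge c\|v\|_{H^1}^2-C\langle v,h_k\rangle^2,\qquad v\in H^1(\R).
$$
Choose smooth functions $\eta_k$ with $\sum_k\eta_k^2=1$, $\eta_k(x_k)=1$ and $\eta_k'=o(1)$, which vary only in the middle thirds of the gaps adjacent to $x_k$. On the support of $\eta_k$ one has $R-H_k=o(1)$. Hence
$$
\int(\ve_x^2+W''(R)\ve^2)=\sum_k\langle L_k(\eta_k\ve),\eta_k\ve\rangle+o(1)\|\ve\|_{L^2}^2 .
$$
Since $\langle\eta_k\ve,h_k\rangle=\langle\ve,h_k\rangle+o(1)\|\ve\|_{L^2}$, we obtain (\ref{coer}).

\medskip\noindent
2. For (\ref{wcoer}), we may assume $x_k=0$. Using $h_k''=W''(H_k)h_k$, we find
$$
\int h_k\,\ve\,L_k\ve=\int h_k\Big(\ve_x^2+\frac12W''(H_k)\ve^2\Big).
$$
Also $\ve_{xx}=W''(H_k)\ve-L_k\ve$. As $W''(H_k)\ge\frac12\ka_*^2$ outside some interval $[-r_0,r_0]$, it follows that
\be\label{gard}
\int h_k[\ve]^2\lesssim\int h_k(L_k\ve)^2+\int_{-r_0}^{r_0}\ve^2 .
\ee

If (\ref{wcoer}) fails, there is a sequence $\ve_m\perp h_k$ with $\int h_k[\ve_m]^2=1$ and $\int h_k(L_k\ve_m)^2\to0$. A subsequence converges weakly in $L^2(h_kdx)$, and locally uniformly, to some $\ve_\infty$. By (\ref{gard}), $\ve_\infty\neq0$. Moreover $L_k\ve_\infty=0$, $\int h_k\ve_\infty^2<\infty$ and $\int h_k\ve_\infty=0$.

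A solution of $L_kv=0$ which is independent of $h_k$ grows like $1/h_k$ at infinity, so it is not in $L^2(h_kdx)$. Thus $\ve_\infty$ is a multiple of $h_k$. The orthogonality condition then gives $\ve_\infty=0$, a contradiction.

\section{Proof of Lemma \ref{Sol}}\label{AppB}

Replacing $W(u)$ by $W(-u)$ if necessary, we assume $\phi=1$. In this appendix we write
$$
a:=e^{-\ka d},\quad K:=K_d,\quad H_1:=H(x+\tfrac d2),\quad H_2:=H(\tfrac d2-x),\quad Z:=\partial_dK,
$$
and $L_v:=-\partial_x^2+W''(v)$.

\smallskip\noindent
1. \emph{Construction.} Since $W'(1)=0$,
$$
|\mu(K)|=|W'(K)-W'(H_1)-W'(H_2)|\lesssim(1-H_1)(1-H_2).
$$
Similarly $|L_KZ|\lesssim(1-H_2)|H_1'|+(1-H_1)|H_2'|$. Both functions are $O(a\sqrt d)$ in $L^2$. Also $\|K+1\|_{L^2}\lesssim\sqrt d$ and $\langle K+1,Z\rangle=2+O(ad)$.

Consider the map
$$
\mathcal M(\rho,s):=\big(L_K\rho-s(K+1),\ \langle\rho,Z\rangle\big),
$$
from $H^2_{\rm even}\times\R$ to $L^2_{\rm even}\times\R$. It is Fredholm of index $0$. Suppose that $\mathcal M(\rho,s)=(g,c)$. Pairing the first component with $Z$ gives
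$$
|s|\lesssim\|g\|_{L^2}+a\sqrt d\,\|\rho\|_{L^2}.
$$
For even $\rho$ one has $\langle\rho,H_1'\rangle=-\langle\rho,H_2'\rangle=\langle\rho,Z\rangle$. Thus (\ref{coer}), applied to $K$, gives
$$
\|\rho\|_{H^2}\lesssim\|g\|_{L^2}+\sqrt d\,|s|+|c| .
$$
Hence $\mathcal M$ is invertible for $d$ large, and $\|\mathcal M^{-1}\|\lesssim\sqrt d$.

The system $\mu(K+\rho)=s(K+1+\rho)$, $\langle\rho,Z\rangle=0$ has the form
$$
\mathcal M(\rho,s)=(-\mu(K),0)+\hbox{quadratic terms in }(\rho,s).
$$
The contraction principle gives a solution with $\|\rho\|_{H^2}+|s|\lesssim ad$. It is $C^1$ in $d$ by the Implicit Function Theorem. Differentiating,
\be\label{drho}
(L_Q-s)\partial_d\rho-s'(Q+1)=-(L_Q-s)Z,\qquad\langle\partial_d\rho,Z\rangle=-\langle\rho,\partial_dZ\rangle .
\ee
The right-hand sides are $O(ad)$, and the operator on the left is $\mathcal M+O(ad)$. Therefore $\|\partial_d\rho\|_{H^2}+|s'|\lesssim ad^{3/2}$.

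It follows that $\frac d{dd}\frac14\|Q+1\|_{L^2}^2=\frac12\langle Q+1,Z+\partial_d\rho\rangle=1+O(ad^2)$, which proves (5).

\smallskip\noindent
2. \emph{The speed.} The equation of $Q$ has the first integral
\be\label{first}
Q'^2=2W(Q)-s(Q+1)^2 .
\ee
At $x=0$ one has $Q'=0$, $1-Q=(2+o(1))A_+\sqrt a$ and $\partial_dQ=O(\sqrt a)$. Evaluating (\ref{first}) at $x=0$ gives the formula for $s$. Differentiating the resulting identity in $d$ gives $|s'|\lesssim a$. This proves (1).

\smallskip\noindent
3. \emph{Pointwise bounds.} Fix $r_0$ large. For $x\ge0$ and $y\le r_0$, statements (2) and (3) follow from Step 1 and the Sobolev embedding. For $y\ge r_0$, the function $T=Q-H_2$ solves
$$
-T''+(V-s)T=s(H_2+1)=O(ae^{-\tilde\ka y}),\qquad V:=\int_0^1W''(H_2+\tau T)\,d\tau,
$$
and $V-s\ge(\frac{19}{20}\tilde\ka)^2$ there. Comparison with $Ca^{9/10}e^{-\frac9{10}\tilde\ka y}$ bounds $T$. The equation then bounds $T''$, and interpolation bounds $T'$. This proves (3).

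Since $\rho=T+1-H_1$, we also get the bounds for $\rho$ and $\rho_x$ in (2). By (3), the terms $s'(Q+1)$ and $(L_Q-s)Z$ in (\ref{drho}) are $O(a^{9/10}e^{-\ga y})$ for $y\ge r_0$. Comparison with $Ca^{9/10}e^{-\ga y}$ bounds $\partial_d\rho$, and (2) is proved.

\smallskip\noindent
4. \emph{The tail.} Let $w:=Q+1$ and $\Gamma(v):=2W(v-1)/v^2$. The function $\Gamma$ is smooth and positive on $[0,\frac32]$, with $\Gamma(0)=\tilde\ka^2$. At $y=0$ one has $w=1+o(1)$ and $w'<0$. By (\ref{first}), $w'=-w\sqrt{\Gamma(w)-s}$ for $y\ge0$. Integrating,
$$
\theta y+\log w=\log w|_{y=0}+\int_w^{w|_{y=0}}\Big(\frac\theta{\sqrt{\Gamma(v)-s}}-1\Big)\frac{dv}v .
$$
The integrand is uniformly bounded, since $\theta^2=\Gamma(0)-s$. As $d,y\to\infty$, the right-hand side tends to its value for the kink itself, namely $\log A_-$. This proves (4). \qed

\begin{thebibliography}{99}

\bibitem{BK} T. Buckmaster and H. Koch, \emph{The Korteweg-de Vries equation at $H^{-1}$ regularity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).

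\bibitem{CJ} G. Chen and J. Jendrej, \emph{Kink networks for scalar fields in dimension $1+1$}, arXiv:2109.14342.

\bibitem{GOSI} K. A. Gorshkov, L. A. Ostrovsky, I. A. Soustova and V. G. Irisov, \emph{Perturbation theory for kinks and its application for multisoliton interactions in hydrodynamics}, Phys. Rev. E 69 (2004), 016614.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Classification of kink clusters for scalar fields in dimension $1+1$}, arXiv:2412.16274.

\bibitem{KvM} M. Kac and P. van Moerbeke, \emph{On an explicitly soluble system of nonlinear differential equations related to certain Toda lattices}, Adv. Math. 16 (1975).

\bibitem{Ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006).

\bibitem{MM1} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. 341 (2008).

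\bibitem{MM2} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011).

\bibitem{MM3} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. 183 (2011).

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002).

\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003).

\bibitem{Mi} T. Mizumachi, \emph{Weak interaction between solitary waves of the generalized KdV equations}, SIAM J. Math. Anal. 35 (2003).

\bibitem{Mo} J. Moser, \emph{Three integrable Hamiltonian systems connected with isospectral deformations}, Adv. Math. 16 (1975).

\bibitem{Mou} A. Moutinho, \emph{On the kink-kink collision problem for the $\phi^6$ model with low speed}, arXiv:2211.09749.

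\bibitem{Mu1} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010).

\bibitem{Mu2} C. Mu\~noz, \emph{The Gardner equation and the stability of multi-kink solutions of the mKdV equation}, arXiv:1106.0648.

\bibitem{Pa} J. M. Palacios, \emph{Local well-posedness for the gKdV equation on the background of a bounded function}, Rev. Mat. Iberoam. 39 (2023).

\bibitem{ZXF} Z. Zhang, T. Xu and E. Fan, \emph{Soliton resolution and asymptotic stability of $N$-soliton solutions for the defocusing mKdV equation with a non-vanishing background}, Physica D 472 (2025), 134526.

\bibitem{Z} P. E. Zhidkov, \emph{Korteweg-de Vries and nonlinear Schr\"odinger equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.

\end{thebibliography}
\end{document}
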